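\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\calo}{\mathcal{O}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Bardos--Tartar conjecture and approximate controllability by initial data for $2D$ stochastic Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the solution operator of the two-dimensional periodic Navier--Stokes equations has dense range in the energy space at every positive time, as conjectured by Bardos and Tartar. In fact, the states that can be continued to all negative times are dense. The result holds on every compact oriented surface, with the free boundary condition if there is a boundary. It also holds pathwise for equations with additive and spatially constant linear multiplicative Gaussian noise, which are therefore almost surely approximately controllable by their initial data. The proof combines the conservation of energy and enstrophy with a cancellation in the nonlinear term near eigenfunctions and a spectral cluster estimate.\medskip\\
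{\bf Keywords:} Navier--Stokes equations, Bardos--Tartar conjecture, backward uniqueness, approximate controllability, ancient solutions.\\
{\bf MSC:} 35Q30; 60H15; 93B05.
\end{abstract}

\section{Introduction}

This paper concerns the two-dimensional Navier--Stokes system
\begin{equation}\label{NS}
\begin{aligned}
&du-\nu\Delta u\,dt+\alpha(t)(u\cdot\nabla)u\,dt+\nabla p\,dt=f\,dt+d\zeta\quad\text{in }\calo,\\
&\dv u=0\ \text{ in }\calo;\qquad u\cdot n=0,\quad \curl u=0\ \text{ on }\partial\calo,
\end{aligned}
\end{equation}
where $\nu>0$ and $\calo$ is a smooth, compact, connected, oriented Riemannian surface whose boundary is smooth or empty. The main examples are a flat torus, the sphere and a bounded planar domain. On a curved surface, $\Delta$ is the Hodge Laplacian and $(u\cdot\nabla)u$ is the covariant derivative. The classical equations correspond to $\alpha\equiv1$, $\zeta\equiv0$. We allow a scalar coefficient $\alpha$ and a rough forcing $\zeta$ because the stochastic equations of Section 4 take this form path by path.

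Let $H$ be the space of square integrable, divergence free vector fields tangent to $\partial\calo$, with norm $|\cdot|$ and scalar product $\ip\cdot\cdot$. Let $\Pi$ be the Leray projection onto $H$, and let $V=H\cap H^1$. The norms of $H^1$, $H^2$ and $L^\infty$ are denoted by $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|_\infty$. We write $u^\perp$ for the rotation of $u$ by $\pi/2$ and set $\nabla^\perp\psi=(\nabla\psi)^\perp$. The Stokes operator
\[
Au=-\nabla^\perp\curl u,\qquad D(A)=\{u\in V\cap H^2;\ \curl u=0\text{ on }\partial\calo\},
\]
is self-adjoint and nonnegative, with compact resolvent and smooth eigenfields. The norms $|u|+\ip{Au}u^{1/2}$ and $|u|+|Au|$ are equivalent to $\|u\|_1$ and $\|u\|_2$. The eigenfields with eigenvalue $\mu>0$ are the fields $\nabla^\perp\varphi$, where $-\Delta\varphi=\mu\varphi$ and $\varphi=0$ on $\partial\calo$. We denote by $P_\lambda$ the spectral projection of $A$ onto the eigenvalues smaller than $\lambda$.

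Set $B(u,v)=\Pi((u\cdot\nabla)v)$ and $B(u)=B(u,u)=\Pi((\curl u)u^\perp)$. Integration by parts gives the conservation laws for energy and enstrophy,
\begin{equation}\label{cons}
\ip{B(u)}u=0,\qquad \ip{B(u)}{Au}=0,\qquad u\in D(A).
\end{equation}
By integration by parts and Sobolev's inequality, we also have, for $v,w\in D(A)$ and smooth $\phi\in H$,
\begin{equation}\label{bil}
|\ip{B(v,w)}\phi|\le\|\nabla\phi\|_\infty|v||w|,\qquad
|B(v,w)|+|B(w,v)|\le C\|v\|_2\|w\|_1 .
\end{equation}

As for the data, $\alpha$ is continuous and real-valued, $f$ is measurable with values in $H$, and $\zeta$ has values in $D(A)$, with $\zeta(0)=0$. We assume that, for some $K\ge1$,
\begin{equation}\label{data}
|\alpha(t)|+|f(t)|\le Ke^{K|t|},\qquad
\|\zeta(t)-\zeta(s)\|_2\le Ke^{K|t|}|t-s|^{2/5}
\end{equation}
whenever $t\le s\le0$ and $s-t\le1$. A strong solution of \eqref{NS} on an interval $I$ is a function $u$ such that $u-\zeta\in L^2_{\rm loc}(I;D(A))\cap H^1_{\rm loc}(I;H)$ and
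\begin{equation}\label{abs}
(u-\zeta)'+\nu Au+\alpha B(u)=f .
\end{equation}
We use the standard forward theory, which follows from \eqref{cons} and \eqref{bil} by Galerkin's method (see \cite{Li}). Each initial value in $V$ gives a unique global strong solution. Each initial value in $H$ gives a unique weak solution, which is strong at later times. Solutions depend continuously, in $H$, on the data.

Let $S(t)$ be the semigroup of the classical equations with a time-independent force. Bardos and Tartar \cite{BT} studied backward uniqueness, that is, the injectivity of $S(t)$, and raised the companion question: \emph{is $S(t)H$ dense in $H$?} For a linear equation, density is dual to backward uniqueness. For a nonlinear equation it is a global question, and the answer can be negative even when backward uniqueness holds (see \cite{GT} and Remark \ref{tamed}). The positive statement for the periodic Navier--Stokes equations is known as the Bardos--Tartar conjecture. Constantin, Foias, Kukavica and Majda \cite{CFKM} proved on the square torus that the states with a backward continuation to all negative times project onto every finite set of low modes, and that they are dense in the weaker norm of $H^{-1}$. Vukadinovic \cite{Vu} obtained density in the energy norm for a class of filtered equations. To our knowledge, the conjecture itself has remained open.

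For stochastic equations, backward uniqueness was studied by Brze\'zniak and Neklyudov \cite{BN} and by Barbu and R\"ockner \cite{BR}. The latter authors interpret density of the range as approximate controllability by the initial datum. They treat it for semilinear heat equations with a globally Lipschitz nonlinearity, and leave it open for their (tamed, three-dimensional) Navier--Stokes system.

Here we prove the Bardos--Tartar conjecture on the torus, in the stronger form concerning all negative times, and on every surface $\calo$ as above. In Section 4 we deduce almost sure approximate controllability for the two-dimensional stochastic equations.

The proof starts from the construction of \cite{CFKM}. By \eqref{cons}, the nonlinear term conserves the indefinite form $\ip{(A-\lambda)u}u$. A degree argument then gives a solution which starts in $P_\lambda H$ in the remote past and satisfies $P_\lambda u(0)=a$, where $a$ is the target. The resulting bound for the high modes is only $|u(0)-a|=O(\lambda^{1/2})$. The new step is to improve this to $O(\lambda^{-1/2})$. We measure the same form around a path which reaches $a$ at a time $s<0$. This gains a factor $e^{2\lambda s}$, at the price of an interaction term between $a$ and the high modes. A direct estimate of this term just fails to be small. We show that it is small because the modes near $\lambda$ evolve almost linearly on $[s,0]$, and a continuity argument then moves $s$ from $0$ to $-\lambda^{-1}\log\lambda$. No arithmetic information on the spectrum is needed.

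\section{The first main result}

By Weyl's law, $A$ has $O(\Lambda)$ eigenvalues below $\Lambda$. Hence we may fix $g\in(0,1]$ such that each interval $[\Lambda,2\Lambda]$, $\Lambda\ge1$, contains a number $\lambda$ at distance at least $g$ from the spectrum of $A$. We call such numbers \emph{admissible}.

\begin{theorem}\label{t1}
Assume \eqref{data}, and let $a$ be a finite linear combination of eigenfields of $A$. There are constants $C$ and $\lambda_0$ such that, for every admissible $\lambda\ge\lambda_0$, equation \eqref{NS} has a strong solution $u$ on $(-\infty,0]$ with
\begin{equation}\label{main}
P_\lambda u(0)=a,\qquad |u(0)-a|\le C\lambda^{-1/2},\qquad
|u(t)|\le C\lambda^{1/2}e^{\nu\lambda|t|}\quad(t\le0).
\end{equation}
In particular, for all $x\in H$ and $\mu,\varepsilon>0$ there is a strong solution on $(-\infty,0]$ with $P_\mu u(0)=P_\mu x$ and $|u(0)-x|<\varepsilon$.
\end{theorem}

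For the classical equations this gives the following statement.

\begin{theorem}\label{t2}
Let $\alpha\equiv1$, $\zeta\equiv0$, and let $f\in H$ be independent of time. Then $\mathcal G=\bigcap_{t\ge0}S(t)H$ is dense in $H$. In particular, $S(T)H$ is dense in $H$ for every $T>0$, and every solution on $[0,T]$ is a limit in $C([0,T];H)$ of solutions defined for all $t\in\mathbb R$.

If $\partial\calo=\emptyset$ and $f$ is smooth, then $\mathcal G$ is dense in $H\cap C^\infty$ for the $C^\infty$ topology.
\end{theorem}

On a flat torus, the spatial mean of $u$ is constant in time if $f$ and $\zeta$ have mean zero. So both theorems also hold in the usual phase space of mean zero fields.

\section{Proofs}

The change of time $t\to\nu t$ preserves the form of \eqref{abs} and \eqref{data}, so we take $\nu=1$. Throughout this section, $\lambda$ is admissible and large, and $a\in P_\lambda H$. The constants $C$ depend only on $\calo$, $g$, $K$ and $a$. The symbol $o(1)$ denotes a quantity which tends to zero as $\lambda\to\infty$, uniformly in the other parameters introduced below. We set
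\[
L=A-\lambda,\qquad P=P_\lambda,\qquad Q=I-P,\qquad F(w)=\ip{Lw}w .
\]
The form $F$ extends to $V$, and $F(w)=F(Pw)+F(Qw)$. Since $\lambda$ is admissible,
\begin{equation}\label{gap}
g|w|\le|Lw|,\qquad F(Pw)\le-g|Pw|^2,\qquad F(Qw)\ge g|Qw|^2 .
\end{equation}
From $\ip{Aw}w=\lambda|w|^2+\ip{Lw}w$ we get
\begin{equation}\label{h1}
\|w\|_1\le C(\lambda^{1/2}|w|+\lambda^{-1/2}|Lw|)\le C\lambda^{1/2}|Lw| .
\end{equation}

Eigenfields of $A$ are stationary solutions of the Euler equations. The first lemma is a quantitative form of this classical fact.

\begin{lemma}\label{null}
For $w\in D(A)$ and $\phi\in H\cap L^\infty$,
\[
|\ip{B(w)}\phi|\le C\lambda^{-1/2}|w|\,|Lw|\,\|\phi\|_\infty .
\]
\end{lemma}

\begin{proof}
Write $w=w_1+w_2$, where $w_1$ is the spectral projection of $w$ onto $[\lambda/2,2\lambda]$. Then $w_1=\nabla^\perp\psi$, where $\psi$ is a combination of scalar eigenfunctions with eigenvalues in this interval, and $\curl w_1=\Delta\psi$. Expansion in eigenfunctions gives
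\begin{gather*}
\|\Delta\psi+\lambda\psi\|_{L^2}+\|\curl w_2\|_{L^2}\le C\lambda^{-1/2}|Lw|,\\
\|\curl w_1\|_{L^2}\le C\lambda^{1/2}|w|,\qquad |w_2|\le C\lambda^{-1}|Lw| .
\end{gather*}
Since $\psi w_1^\perp=-\frac12\nabla(\psi^2)$ is a gradient, we have $B(w)=\Pi G$, where
\[
G=(\Delta\psi+\lambda\psi)w_1^\perp+(\curl w_2)w^\perp+(\curl w_1)w_2^\perp .
\]
By the Cauchy--Schwarz inequality, $\|G\|_{L^1}\le C\lambda^{-1/2}|w||Lw|$.
\end{proof}

We shall also use the following spectral cluster estimate. If $\mu\ge1$ and $\psi$ is a combination of eigenfunctions of the scalar Laplacian whose eigenvalues have square roots in $[\mu,\mu+1]$, then
\begin{equation}\label{cluster}
\|\psi\|_\infty\le C\mu^{1/2}\|\psi\|_{L^2}.
\end{equation}
See \cite{Ho} for closed surfaces, and \cite{So} (also \cite{Gr}) for the Dirichlet problem. On a flat torus, \eqref{cluster} follows by counting lattice points in an annulus.

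From now on, $D=\lambda^{3/5}$, and $E$ is the spectral projection of $A$ onto $[\lambda-D,\lambda+D]$.

\begin{lemma}\label{band}
For $w\in D(A)$, we have $|EB(w)|\le CD^{1/2}\lambda^{-1/2}|w|\,|Lw|$.
\end{lemma}

\begin{proof}
Let $\phi=\nabla^\perp\psi\in EH$ with $|\phi|=1$. The square roots of the eigenvalues involved lie in $O(D\lambda^{-1/2})$ unit intervals, at distance of order $\lambda^{1/2}$ from the origin. By \eqref{cluster} and the Cauchy--Schwarz inequality,
\[
\|\psi\|_\infty\le CD^{1/2}\|\psi\|_{L^2}\le CD^{1/2}\lambda^{-1/2},\qquad
\|\Delta\psi\|_\infty\le CD^{1/2}\lambda^{1/2}.
\]
As $\psi=0$ on $\partial\calo$, the interior and boundary gradient estimates for the Poisson equation, on balls of radius $\lambda^{-1/2}$, give
\[
\|\phi\|_\infty\le C(\lambda^{1/2}\|\psi\|_\infty+\lambda^{-1/2}\|\Delta\psi\|_\infty)\le CD^{1/2}.
\]
Apply Lemma \ref{null} and take the supremum over $\phi$.
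\end{proof}

\subsection*{Proof of Theorem \ref{t1}}

\noindent{\bf Step 1. Reference paths.}
Let $v$ be a path in $D(A)$ such that $v-\zeta$ is locally Lipschitz, and set $B_vw=B(v,w)+B(w,v)$. In terms of $y=e^{\lambda t}(u-v)$, equation \eqref{abs} reads
\begin{equation}\label{yeq}
y'+Ly+\alpha e^{-\lambda t}B(y)+\alpha B_vy=e^{\lambda t}h,
\end{equation}
where
\begin{equation}\label{h}
h=f-(v-\zeta)'-Av-\alpha B(v).
\end{equation}
We multiply \eqref{yeq} by $Ly$ and by $y$. By \eqref{cons}, the term $B(y)$ disappears in both cases, and for a.e.\ $t$,
\begin{gather}
\frac d{dt}F(y)+2|Ly|^2=2\ip{e^{\lambda t}h-\alpha B_vy}{Ly},\label{Fid}\\
\Big|\frac d{dt}|y|\Big|\le|Ly|+|\alpha||B_vy|+e^{\lambda t}|h| .\label{Eid}
\end{gather}

Our first reference path serves only to remove the roughness of $\zeta$. For each integer $m\ge0$, divide $[-m-1,-m]$ into $\lceil\lambda^{5/3}e^{5Km}\rceil$ equal intervals. Let $\zeta_\lambda$ be the piecewise linear interpolation of $\zeta$ on this grid. Set $\bar v=\zeta-\zeta_\lambda$, and let $\bar h$ be given by \eqref{h} with $v=\bar v$. Then $\bar v$ vanishes at integer times and, by \eqref{data},
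\begin{equation}\label{vbar}
(1+|\alpha(t)|)\|\bar v(t)\|_2\le C\lambda^{-2/3},\qquad
|\zeta_\lambda'(t)|+|\bar h(t)|\le C\lambda e^{4K|t|}.
\end{equation}
Together with \eqref{bil} and \eqref{h1}, this yields
\begin{equation}\label{small}
|\alpha||B_{\bar v}y|\le C\lambda^{-1/6}|Ly|,\qquad
\int_{-\infty}^0e^{2\lambda t}|\bar h|^2dt\le C\lambda .
\end{equation}
If $\zeta\equiv0$, then $\bar v=\zeta_\lambda=0$.

\medskip\noindent{\bf Step 2. A two-point problem.}
This step adapts the construction of \cite{CFKM}. Fix an integer $R\ge1$. For $\theta\in[0,1]$ and $\xi\in PH$, let $y$ be the strong solution on $[-R,0]$ of
\[
y'+Ly+\theta\alpha\big(e^{-\lambda t}B(y)+B_{\bar v}y\big)=\theta e^{\lambda t}\bar h,\qquad y(-R)=\xi .
\]
The map $\Phi_\theta(\xi)=Py(0)-\theta a$ sends the finite-dimensional space $PH$ into itself and is continuous in $(\theta,\xi)$. By \eqref{Fid} and \eqref{small}, for large $\lambda$,
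\[
F(y(0))+\int_{-R}^0|Ly|^2dt\le F(\xi)+C\lambda .
\]
If $\Phi_\theta(\xi)=0$, then $F(Py(0))=F(\theta a)\ge-\lambda|a|^2$. So, by \eqref{gap},
\begin{equation}\label{crude}
g|\xi|^2+F(Qy(0))+\int_{-R}^0|Ly|^2dt\le C\lambda .
\end{equation}
Thus the zeros of $\Phi_\theta$ are bounded uniformly in $\theta$. The map $\Phi_0=e^{-RL}|_{PH}$ is a linear isomorphism. By homotopy invariance of the Brouwer degree, $\Phi_1$ has a zero.

Let $\bar y$ be the corresponding solution. Then $u=\bar v+e^{-\lambda t}\bar y$ solves \eqref{abs} on $[-R,0]$, with
\[
u(-R)\in PH,\qquad Pu(0)=a,
\]
and $\bar y$ satisfies \eqref{crude}. We keep this solution $u$ fixed in Steps 3 and 4, and change only the reference path.

\medskip\noindent{\bf Step 3. A family of reference paths.}
Let $\tau=\lambda^{-1}\log\lambda$ and $s\in[-\tau,0]$. Let $\chi_s(t)$ be equal to $0$ for $t\le s-1/\lambda$, equal to $1$ for $t\ge s$, and affine in between. Define
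\[
v_s=\bar v+\chi_s(a+\zeta_\lambda),\qquad y_s=e^{\lambda t}(u-v_s),
\]
and let $h_s$ be given by \eqref{h} with $v=v_s$. We have $v_s=a+\zeta$ on $[s,0]$, and $v_s=\bar v$ before time $s-1/\lambda$. Hence
\begin{equation}\label{ends}
y_s(0)=u(0)-a\in QH,\qquad y_s(-R)\in PH .
\end{equation}
Moreover, $(v_s-\zeta)'=\chi_s'(a+\zeta_\lambda)-(1-\chi_s)\zeta_\lambda'$, which vanishes on $(s,0)$. By \eqref{vbar}, we get $|h_s|\le C\lambda e^{4K|t|}$ for $t<s$, and $|h_s|\le C$ for $t>s$. Since $e^{2\lambda s}\ge\lambda^{-2}$, it follows that
\begin{equation}\label{hs}
\int_{-R}^0e^{2\lambda t}|h_s|^2dt\le C\big(\lambda e^{2\lambda s}+\lambda^{-1}\big)\le C\lambda e^{2\lambda s}.
\end{equation}

We now set
\begin{equation}\label{XY}
Z(s)=F(u(0)-a)+\int_{-R}^0|Ly_s|^2dt+\lambda e^{2\lambda s},\qquad
Y(s)=\frac{Z(s)}{\lambda e^{2\lambda s}} .
\end{equation}
The three terms of $Z(s)$ are nonnegative. We have $y_s=\bar y-e^{\lambda t}\chi_s(a+\zeta_\lambda)$, and $|L(a+\zeta_\lambda)|\le C\lambda$ on $[-1,0]$. Therefore $Y$ is continuous on $[-\tau,0]$ and, by \eqref{crude},
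\begin{equation}\label{Y0}
Y(0)\le C .
\end{equation}

\medskip\noindent{\bf Step 4. The main estimate.}
We claim that, for all large $\lambda$ and all $s\in[-\tau,0]$,
\begin{equation}\label{claim}
Y(s)\le\lambda^{1/10}\quad\Longrightarrow\quad Y(s)\le C .
\end{equation}
Fix $s$ with $Y(s)\le\lambda^{1/10}$, and omit the index $s$ from $\chi$, $v$, $y$ and $h$. Put $N=Z(s)^{1/2}$ and $J=[s-1/\lambda,0]$. The length of $J$ is at most $2\tau$. By \eqref{gap}, \eqref{ends} and \eqref{hs},
\begin{equation}\label{N}
|y(0)|^2+F(y(0))+\int_{-R}^0\big(|Ly|^2+e^{2\lambda t}|h|^2\big)dt\le CN^2 .
\end{equation}
In particular,
\begin{equation}\label{L1}
\int_J\big(|Ly|+e^{\lambda t}|h|\big)dt\le C\tau^{1/2}N .
\end{equation}
The assumption on $Y(s)$ will be used only in the form
\begin{equation}\label{ampl}
e^{-\lambda t}N\le C(\lambda Y(s))^{1/2}\le C\lambda^{11/20},\qquad t\in J .
\end{equation}

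\smallskip\noindent{\it (i) The size of $y$ on $J$.}
On $J$, both $\alpha$ and $\|v\|_2$ are bounded. By \eqref{bil} and \eqref{h1},
\begin{equation}\label{Bv}
|\alpha||B_vy|\le C(\lambda^{1/2}|y|+|Ly|)\quad\text{on }J .
\end{equation}
We insert this in \eqref{Eid} and apply Gronwall's lemma backward from $t=0$. Since $\lambda^{1/2}\tau\le1$, estimates \eqref{N} and \eqref{L1} give
\begin{equation}\label{sup}
\sup_J|y|\le CN .
\end{equation}

\smallskip\noindent{\it (ii) The modes near $\lambda$.}
We have $|LEw|\le D|w|$ and $D\tau\le1$. Hence the group $e^{-tL}$ is uniformly bounded on $EH$ for $|t|\le2\tau$. Apply $E$ to \eqref{yeq} and solve backward from $t=0$. For $t\in J$, we obtain
\[
Ey(t)=e^{-tL}Ey(0)+r(t),\qquad r(t)\in EH .
\]
By Lemma \ref{band} and \eqref{Bv}, and then by \eqref{L1}, \eqref{ampl} and \eqref{sup},
\begin{align*}
\sup_J|r|&\le C\int_J\Big(D^{1/2}\lambda^{-1/2}e^{-\lambda t}|y||Ly|+\lambda^{1/2}|y|+|Ly|+e^{\lambda t}|h|\Big)dt\\
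&\le CN\big(D^{1/2}\lambda^{1/20}\tau^{1/2}+\lambda^{1/2}\tau+\tau^{1/2}\big)
\le CN\lambda^{-3/20}(\log\lambda)^{1/2}.
\end{align*}
Since $y(0)\in QH$, we have $|LEy(0)|^2\le D\,F(y(0))\le DN^2$. Consequently,
\begin{equation}\label{LE}
\sup_J|LEy|\le CD^{1/2}N+D\sup_J|r|\le CN\lambda^{9/20}(\log\lambda)^{1/2}.
\end{equation}
What matters in \eqref{LE} is that the exponent is smaller than $1/2$.

\smallskip\noindent{\it (iii) The interaction with the target.}
By \eqref{cons}, $\ip{B(y+\kappa a)}{L(y+\kappa a)}=0$ for all real $\kappa$. The coefficient of $\kappa$ in this identity gives
\[
\ip{B_ay}{Ly}=-\ip{B(y)}{La}.
\]
The field $La=Aa-\lambda a$ is smooth, and $\|La\|_\infty+\|\nabla La\|_\infty\le C\lambda$. Write $y=Ey+\tilde y$, so that $|\tilde y|\le D^{-1}|Ly|$ and
\[
B(y)=B(Ey)+B(Ey,\tilde y)+B(\tilde y,y).
\]
We use Lemma \ref{null} for the first term and the first inequality in \eqref{bil} for the other two. This gives
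\[
|\ip{B_ay}{Ly}|\le C\lambda^{1/2}|y||LEy|+C\lambda D^{-1}|y||Ly| .
\]
By \eqref{L1}, \eqref{sup} and \eqref{LE},
\begin{equation}\label{inta}
\begin{aligned}
\int_J|\ip{B_ay}{Ly}|\,dt
&\le CN^2\big(\lambda^{19/20}(\log\lambda)^{1/2}\tau+\lambda^{2/5}\tau^{1/2}\big)\\
&\le CN^2\lambda^{-1/20}(\log\lambda)^{3/2}.
\end{aligned}
\end{equation}

\smallskip\noindent{\it (iv) The rest of the reference path.}
Write $v=\chi a+z$, where $z=(1-\chi)\bar v+\chi\zeta$. Outside $J$, we have $z=\bar v$, and \eqref{small} applies. On $J$, by \eqref{data} and \eqref{vbar},
\[
\|z\|_2\le C(\lambda^{-2/3}+\tau^{2/5})\le C\lambda^{-1/3}.
\]
Thus $|\alpha||B_zy|\le C\lambda^{-1/3}(\lambda^{1/2}|y|+|Ly|)$ on $J$. By \eqref{N}, \eqref{L1} and \eqref{sup},
\begin{equation}\label{intz}
\int_{-R}^0|\alpha||B_zy||Ly|\,dt\le CN^2\big(\lambda^{-1/6}+\lambda^{1/6}\tau^{1/2}\big)=o(1)N^2 .
\end{equation}

\smallskip
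We now integrate \eqref{Fid} over $[-R,0]$. We have $F(y(-R))\le0$ by \eqref{ends}, and $B_v=\chi B_a+B_z$, where $\chi$ is supported in $J$. Also $2e^{\lambda t}|h||Ly|\le|Ly|^2+e^{2\lambda t}|h|^2$. Hence \eqref{hs}, \eqref{inta} and \eqref{intz} give
\[
F(y(0))+\int_{-R}^0|Ly|^2dt\le C\lambda e^{2\lambda s}+o(1)N^2 .
\]
In other words, $Z(s)\le C\lambda e^{2\lambda s}+o(1)Z(s)$. This proves \eqref{claim}.

\medskip\noindent{\bf Step 5. Conclusion.}
Take $\lambda$ so large that $\lambda^{1/10}$ exceeds the constants in \eqref{Y0} and \eqref{claim}. Since $Y$ is continuous, it cannot reach the value $\lambda^{1/10}$ on $[-\tau,0]$. Therefore $Y(-\tau)\le C$, and so
\begin{equation}\label{final}
g|u(0)-a|^2\le F(u(0)-a)\le Z(-\tau)\le C\lambda e^{-2\lambda\tau}=C\lambda^{-1}.
\end{equation}
Next, by \eqref{gap}, \eqref{Eid} and \eqref{small}, we have $\frac d{dt}|\bar y|^2\le C(|L\bar y|^2+e^{2\lambda t}|\bar h|^2)$. Then \eqref{small} and \eqref{crude} give $|\bar y(t)|^2\le C\lambda$ on $[-R,0]$. Thus $u$ satisfies \eqref{main} on $[-R,0]$, with $C$ and $\lambda_0$ independent of $R$.

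It remains to let $R\to\infty$, with $\lambda$ fixed. Denote the solution by $u^R$, and set $w^R=u^R-\bar v$. Fix an integer $m\ge1$ and take $R>m$. By \eqref{gap} and \eqref{crude}, the functions $w^R$ are bounded in $L^2(-m-1,0;D(A))$. So there are times $t_R\in[-m-1,-m]$ at which $\|w^R(t_R)\|_1$ is bounded. By \eqref{cons} and \eqref{bil},
\[
\frac d{dt}\big(|w^R|^2+\ip{Aw^R}{w^R}\big)\le C\big(\|w^R\|_1^2+|\bar h|^2\big).
\]
Hence $w^R$ is bounded in $L^\infty(-m,0;V)$ and, by the equation, in $H^1(-m,0;H)$. By the Aubin--Lions lemma and a diagonal argument, a subsequence converges in $C([-m,0];H)\cap L^2(-m,0;V)$, and weakly in $L^2(-m,0;D(A))$, for every $m$. The limit gives a strong solution on $(-\infty,0]$ which satisfies \eqref{main}.

For the last assertion, take $a=P_{\mu'}x$, with $\mu'\ge\mu$ so large that $|x-a|<\varepsilon/2$, and then take $\lambda$ large.\qed

\subsection*{Proof of Theorem \ref{t2}}

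If $u$ is a solution on $(-\infty,0]$, then $u(0)=S(t)u(-t)$ for every $t\ge0$, so $u(0)\in\mathcal G$. By Theorem \ref{t1}, these values are dense in $H$. Each such solution extends to all positive times. Hence the approximation of solutions on $[0,T]$ follows from continuous dependence on the initial value.

Now let $\partial\calo=\emptyset$ and let $f$ be smooth. By parabolic regularity, for each $k$ and $\delta>0$ the map $S(\delta):H\to H^k$ is continuous, and $S(\delta)x\to x$ in $H^k$ as $\delta\to0$ for smooth $x\in H$. Given such an $x$, choose $x_j\in\mathcal G$ with $x_j\to x$ in $H$. Then $S(\delta)x_j\in\mathcal G$, and $S(\delta)x_j\to S(\delta)x$ in $H^k$. Letting $\delta\to0$ completes the proof.\qed

\begin{remark}\label{cost}
Theorem \ref{t1} bounds the cost of the control. Let $a$ be a fixed finite combination of eigenfields and let $\varepsilon$ be small. There is an admissible $\lambda$ comparable to $\varepsilon^{-2}$ for which the error in \eqref{main} is at most $\varepsilon$. So $a$ is reached within $\varepsilon$, at any time $T>0$, from an initial value of norm at most $C\varepsilon^{-1}\exp(CT\varepsilon^{-2})$.
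\end{remark}

\section{The second main result, approximate\\ controllability of the stochastic\\ Navier--Stokes equations}

We turn to the It\^o equation
\begin{equation}\label{SNS}
dX+\big(\nu AX+B(X)\big)dt=f\,dt+\sigma X\,d\beta+dW,\qquad X(0)=x\in H,
\end{equation}
where $\sigma\in\mathbb R$, $f\in L^\infty_{\rm loc}([0,\infty);H)$, and
\begin{equation}\label{W}
W(t)=\sum_{j=1}^\infty\mu_je_j\beta_j(t),\qquad e_j\in D(A),\qquad\sum_{j=1}^\infty\mu_j^2\|e_j\|_2^2<\infty .
\end{equation}
Here $\beta,\beta_1,\beta_2,\dots$ are independent real Brownian motions. No nondegeneracy of the noise is assumed.

We use the exponential rescaling, as in \cite{BR}. Set
\[
\alpha(t)=\exp\big(\sigma\beta(t)-\tfrac12\sigma^2t\big),\qquad
\zeta(t)=\int_0^t\alpha(s)^{-1}dW(s).
\]
By It\^o's product rule, $X$ solves \eqref{SNS} if and only if $u=\alpha^{-1}X$ solves
\begin{equation}\label{path}
(u-\zeta)'+\nu Au+\alpha B(u)=\alpha^{-1}f,\qquad u(0)=x .
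\end{equation}
By \eqref{W} and the Burkholder--Davis--Gundy inequality, $\mathbb E\|\zeta(t)-\zeta(s)\|_2^q\le C_{q,T}|t-s|^{q/2}$ for $s,t\in[0,T]$ and $q\ge2$. By Kolmogorov's criterion, there is an event $\Omega_0$ of probability one on which $\alpha$ is continuous and positive, and $\zeta$ is locally $2/5$-H\"older continuous in $D(A)$. On $\Omega_0$, equation \eqref{path} can be solved for all $x$ at once. This defines a version $X^x$ of the solution of \eqref{SNS} which is continuous in $x$.

\begin{theorem}\label{t3}
For every $\omega\in\Omega_0$ and every $T>0$, the set $\{X^x(T,\omega);\ x\in H\}$ is dense in $H$. More precisely, for all $x_T\in H$ and $\mu,\varepsilon>0$ there is $x\in V$, depending on $\omega$, such that
\[
P_\mu X^x(T,\omega)=P_\mu x_T,\qquad |X^x(T,\omega)-x_T|<\varepsilon .
\]
Moreover, for all $T,\varepsilon>0$ and every $H$-valued random variable $\Xi$, there is a random initial value $x$, taking countably many values, such that $|X^x(T)-\Xi|<\varepsilon$ almost surely.
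\end{theorem}

\noindent{\bf Proof of Theorem \ref{t3}.}
Fix $\omega\in\Omega_0$. On $[-T,0]$, consider the data
\[
\alpha(T+t),\qquad \alpha(T+t)^{-1}f(T+t),\qquad \zeta(T+t)-\zeta(T).
\]
For $t<-T$, extend the first and third by their values at $-T$, and the second by zero. The extended data satisfy \eqref{data}, with $K$ depending on $\omega$ and $T$. Apply the last assertion of Theorem \ref{t1} with target $x_T/\alpha(T)$ and accuracy $\varepsilon/\alpha(T)$. Let $u$ be the resulting solution, and set $x=u(-T)\in V$. By forward uniqueness for \eqref{path}, we have $X^x(T,\omega)=\alpha(T)u(0)$. This gives the first two assertions.

For the last one, let $(x_k)$ be a dense sequence in $H$. By continuity in $x$, the sequence $(X^{x_k}(T,\omega))$ is dense in $H$ for every $\omega\in\Omega_0$. The smallest $k$ such that $|X^{x_k}(T)-\Xi|<\varepsilon$ is a random variable, and we take $x=x_k$ for this $k$.\qed

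\begin{remark}\label{tamed}
The corresponding statement is false for the tamed three-dimensional equations, for which it is suggested at the end of \cite{BR}. These equations contain a damping term $g_N(|X|_{\mathbb R^3}^2)X$ with $g_N(r)\ge(r-N-1)/\nu$. Take the noise $\sigma X\,d\beta$, where $\sigma=0$ is allowed. The energy inequality for $u=\alpha^{-1}X$ on a bounded domain gives
\[
\frac d{dt}|u|^2\le C|u|^2-c\,\alpha^2|u|^4,\qquad c>0 .
\]
Thus $|X^x(T)|$ is bounded by a random variable independent of $x$, and the range is not dense. In particular, backward uniqueness does not by itself imply approximate controllability of a nonlinear equation.
\end{remark}

\begin{remark}
The proof of Theorem \ref{t1} uses the exact conservation of enstrophy for solutions of exponentially large size. This is lost under the no-slip boundary condition, in three dimensions, and after the rescaling of a multiplicative noise that depends on the space variable. Our results do not cover these cases.
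\end{remark}

\end{document}
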